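\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ES}{\mathscr{S}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\pcd}{pcd}
\DeclareMathOperator{\vas}{vas}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{introth}{Theorem}
\renewcommand{\theintroth}{\Alph{introth}}
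\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title{Cohomological dimension of orthogonal Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Shimura variety of a rational quadratic space of signature $(n,2)$ and Witt index two has coherent cohomological dimension $n-2$. In particular, the moduli space of complex K3 surfaces of any degree, with rational double points allowed, has cohomological dimension $17$. The formula also holds for the integral models and their special fibers at every odd prime whose square does not divide the discriminant. The proof constructs an affine stratification of optimal length up to successive finite covers, using holomorphic Borcherds products whose zeros lie on Hecke translates of one special divisor.
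\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

In this paper we determine the cohomological dimension of the Shimura varieties attached to rational quadratic spaces of signature $(n,2)$, in characteristic zero and modulo $p$. The main example is the moduli space of K3 surfaces.

\medskip

The \emph{cohomological dimension} $\cd(X)$ of a separated noetherian scheme $X$ is the largest $q$ such that $H^q(X,\F)\neq0$ for some coherent sheaf $\F$. It is $0$ for an affine variety and $\dim X$ for a projective one. For moduli spaces, interest in this number goes back to Looijenga's conjecture that $\mathcal M_g$ is a union of $g-1$ affine open subsets; see \cite{HL,RV,FP}. The problem of computing it for $\mathcal A_g$ is raised in \cite{Gr}. Bruinier and Raum \cite{BR} have shown that bounds of this kind imply the convergence of formal Fourier--Jacobi series.

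Let $\mathscr F_{2d}$ be the $19$-dimensional moduli space of primitively polarized complex K3 surfaces of degree $2d$ with at worst rational double points. It contains complete subvarieties of dimension $17$ and is not complete, so
\[
17\le \cd(\mathscr F_{2d})\le 18 .
\]
Two classical results point to the smaller value:
\begin{itemize}
\item by Borel--Serre \cite{BS}, the corresponding arithmetic group has virtual cohomological dimension $19+17$;
\item by van der Geer--Katsura \cite{GK}, the $18$th power of the Hodge class vanishes.
\end{itemize}
Neither controls arbitrary coherent sheaves. The same gap between $n-2$ and $n-1$ occurs for every orthogonal modular variety of dimension $n\geq 3$ and rational rank two. Over $\C$, the case $n=3$ is settled by Igusa's cusp forms of degree two (cf.\ \cite{BR}), and convergence of formal Fourier--Jacobi series is known for various special lattices; see for example \cite{Ao,WW}. To our knowledge, the cohomological dimension has not been determined for general $n$, nor for the reductions modulo $p$.

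\medskip

We now fix some notation. Let $(L,Q)$ be an even lattice of signature $(n,2)$ with $n\geq1$, let $V=L\otimes\Q$, and let $r\in\{0,1,2\}$ be the Witt index of $V$. One has $r=2$ whenever $n\ge5$. Let $\D$ be the associated Hermitian symmetric domain, of dimension $n$.

\begin{introth}[Corollary \ref{C: complex}]\label{A}
For every arithmetic subgroup $\Gamma$ of $\mathrm O(V)$ preserving $\D$,
\[
\cd(\Gamma\backslash\D)=n-r.
\]
In particular, $\cd(\mathscr F_{2d})=17$ for all $d\geq 1$.
\end{introth}

Only the case $r=2$ requires work. We deduce it from a geometric statement about integral models. Roth and Vakil \cite{RV} bound the cohomological dimension by the length of a stratification into affine pieces. We use a weaker notion, in which one may pass to a finite cover before removing each affine open set. The least number of steps needed to reach an affine scheme in this way is denoted by $\vas(X)$; see Definition \ref{D: vas}.

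\begin{introth}[Theorem \ref{T: main}]\label{B}
Assume that $r=2$. Let $p$ be an odd prime with $p^2\nmid[L^\vee:L]$, and let $\ES$ be the integral model over $\Z_{(p)}$ of the $\GSpin$ Shimura variety of $L$, with sufficiently small level away from $p$. Let $k$ be a field of characteristic $0$ or $p$.
\begin{enumerate}
\item We have $\vas(\ES)=\cd(\ES)=\vas(\ES_k)=\cd(\ES_k)=n-2$.
\item If $k$ is algebraically closed, then every perverse sheaf on $\ES_k$, with coefficients in a finite field of characteristic invertible in $k$, has no cohomology in degrees greater than $n-2$. This bound is sharp.
\end{enumerate}
\end{introth}

The theorem includes the primes dividing $[L^\vee:L]$ exactly once, where the reduction is singular. We stress that the finite covers in the definition of $\vas$ are used in the proof. For $n\geq4$ we do \emph{not} obtain a stratification or a covering of the variety itself by $n-1$ affine subvarieties. That literal analogue of Looijenga's conjecture is not settled here; see Remark \ref{R: honest}.

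\medskip

The proof is an induction on $n$. We look for a cusp form all of whose zeros lie on special divisors which again have Witt index two. The non-vanishing locus of a cusp form is affine, and after $n-2$ steps we arrive at products of two modular curves, which are affine too. The pattern resembles the use of the Hodge bundle on successive strata in Oort's work \cite{Oo}.

Borcherds products have been used to cut orthogonal modular varieties by special divisors in \cite{BKPS,Ma}. Bruinier \cite{Br} constructed meromorphic products supported on a prescribed infinite set of special divisors, and holomorphic products whose divisor contains a prescribed special divisor; see also \cite{BM}. We need holomorphy and control of the whole divisor at the same time. For $x\in V$ with $Q(x)>0$, let $\D_x\subset\D$ be the divisor orthogonal to $x$.

\begin{introth}[Theorem \ref{T: product}]\label{C}
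Let $n\ge3$, and let $x_0\in L^\vee$ with $Q(x_0)>0$. For infinitely many primes $\ell$, there is a holomorphic Borcherds product which vanishes on $\D_{x_0}$ and whose zero set is a union of divisors $\D_x$ with
\[
x\in x_0+L,\qquad Q(x)\in\{\ell^{2j}Q(x_0)\mid j\ge0\}.
\]
\end{introth}

By Witt's theorem, all these divisors are Hecke translates of $\D_{x_0}$. The point of the proof is that the Fourier coefficients of a cusp form oscillate along the sequence $\ell^{2j}Q(x_0)$, and therefore satisfy a linear relation with non-negative coefficients.

Theorem \ref{B} has the following consequence for the minimal compactification $\ES_k^*$. It is an analogue, for orthogonal groups and also in characteristic $p$, of the theorem of Bruinier and Raum on formal Siegel modular forms.

\begin{introth}[Corollaries \ref{C: formal} and \ref{C: connected}]\label{Dd}
Keep the assumptions of Theorem \ref{B}.
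\begin{enumerate}
\item Every section of a vector bundle on $\ES_k^*$ over the formal completion along the boundary comes from a unique global section.
\item In any irreducible variety of dimension $n$ which is finite over $\ES_k^*$, the preimage of the boundary is connected.
\end{enumerate}
\end{introth}

The paper is organized as follows. Section \ref{S: cd} contains the general facts on cohomological dimension that we use. In section \ref{S: Borcherds} we prove Theorem \ref{C} and construct the cusp forms. In section \ref{S: models} we extend these forms to integral models and prove Theorems \ref{A} and \ref{B}. Section \ref{S: applications} gives the applications and discusses K3 surfaces and Siegel threefolds.

\section{Recollections on cohomological dimension}\label{S: cd}

All schemes in this section are noetherian and separated. The arguments are variants of those in \cite{Ha,RV}. We include them because we work over $\Z_{(p)}$ as well as over fields.

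\subsection{Virtual affine stratifications}

\begin{definition}\label{D: vas}
Set $\vas(\emptyset)=-1$. For $m\ge0$, we write $\vas(X)\le m$ if there are a finite surjective morphism $X'\to X$ and a closed subscheme $Y\subset X'$ such that $X'\smallsetminus Y$ is affine and $\vas(Y)\le m-1$. The \emph{virtual affine stratification number} $\vas(X)$ of a non-empty scheme $X$ is the least such $m$, or $\infty$ if there is none.
\end{definition}

\begin{lemma}\label{L: vas}
\begin{enumerate}
\item If $Z\to X$ is an affine morphism, then $\vas(Z)\le\vas(X)$.
\item If $Z\to X$ is finite and surjective, then $\vas(Z)=\vas(X)$.
\item We have $\vas(X_1\sqcup X_2)=\max(\vas(X_1),\vas(X_2))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), pull back $X'$ and $Y$ to $Z$ and use induction on $\vas(X)$. For (2), use (1) and the fact that finite surjective morphisms are stable under composition. For (3), take disjoint unions of the data and use induction.
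\end{proof}

\subsection{Two vanishing statements}

We set $\cd(\emptyset)=-1$. Cohomology commutes with filtered colimits, so $\cd(X)$ also bounds the cohomology of quasi-coherent sheaves. Hence $\cd(Z)\le\cd(X)$ if $Z\to X$ is affine. We will use two standard facts \cite{Ha}. A projective scheme of dimension $n$ over a field has cohomological dimension $n$. An irreducible quasi-projective variety of dimension $n$ which is not complete has cohomological dimension at most $n-1$ (Lichtenbaum's theorem).

\begin{proposition}\label{P: coherent}
We have $\cd(X)\le\vas(X)$.
\end{proposition}

\begin{proof}
We first show that $\cd(X)\le\cd(X')$ if $h:X'\to X$ is finite and surjective. Let $q=\cd(X)$, which is finite, and suppose that $q>\cd(X')$. The functor $H^q(X,-)$ is right exact on coherent sheaves. Choose a coherent sheaf $\F$ with $H^q(X,\F)\ne0$ whose support is minimal. By d\'evissage we may assume that $\F$ is an $\OO_Z$-module, where $Z$ is its support and is integral. Let $\mathcal B=h_*\OO_{h^{-1}(Z)}$, and consider evaluation at $1$:
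\[
\mathcal Hom_{\OO_Z}(\mathcal B,\F)\longrightarrow\F .
\]
The source is the direct image of a coherent sheaf on $X'$, so its $H^q$ vanishes. The map is surjective at the generic point of $Z$, so $H^q$ of its cokernel vanishes by minimality. Thus $H^q(X,\F)=0$, a contradiction.

By induction, it remains to prove that $\cd(X)\le m$ if $Y\subset X$ is closed, $U=X\smallsetminus Y$ is affine, $m\geq0$ and $\cd(Y)\le m-1$. The inclusion $j:U\to X$ is affine, so $j_*j^*\F$ has no higher cohomology. The kernel and cokernel of $\F\to j_*j^*\F$ are supported on $Y$. They are therefore filtered colimits of finite successive extensions of coherent $\OO_Y$-modules, and have no cohomology above degree $m-1$. The two long exact sequences give $H^q(X,\F)=0$ for $q>m$.
\end{proof}

Let now $X$ be of finite type over an algebraically closed field $k$. Fix a finite field of coefficients whose characteristic is invertible in $k$. Let $\pcd(X)$ be the largest $q$ such that $H^q(X,P)\ne0$ for some perverse sheaf $P$, and set $\pcd(\emptyset)=-1$.

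\begin{proposition}\label{P: perverse}
We have $\pcd(X)\le\vas(X)$.
\end{proposition}

\begin{proof}
Let $h:X'\to X$ be finite and surjective, and let $q=\pcd(X)$. Then $H^q(X,-)$ is right exact on perverse sheaves, and it is non-zero on some simple object $P=\IC(Z,\mathcal L)$. Choose an irreducible subvariety $Z'\subset X'$ mapping onto $Z$, and let $g:Z'\to Z$ be the induced map. Over a dense open subset of $Z$, it is the composite of a universal homeomorphism and a finite \'etale cover. There the local system $g_*g^*\mathcal L$ surjects onto $\mathcal L$. Intermediate extension preserves surjections and commutes with finite direct image. So $P$ is a quotient of $h_*\IC(Z',g^*\mathcal L)$, and $q\le\pcd(X')$.

Next let $i:Y\to X$ be a closed immersion whose complement $j:U\to X$ has $U$ affine. Suppose that $\pcd(Y)\le m-1$ with $m\geq 0$. For a perverse sheaf $P$, the complex $i^!P$ lies in perverse degrees $0$ and $1$, and $H^q(U,P)=0$ for $q>0$ by Artin's theorem; see \cite[4.1]{BBD}. The triangle $i_*i^!P\to P\to Rj_*j^*P$ gives $H^q(X,P)=0$ for $q>m$. We conclude by induction.
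\end{proof}

\section{Borcherds products supported on Hecke translates}\label{S: Borcherds}

In this section we work over $\C$. We write $(x,y)=Q(x+y)-Q(x)-Q(y)$, and $L^\vee$ denotes the dual lattice. The domain $\D$ is one of the two components of
\[
\{[z]\in\mathbb P(V_\C)\mid (z,z)=0,\ (z,\bar z)<0\}.
\]
Let $\mathrm O^+(L)$ be its stabilizer in $\mathrm O(L)$, and let $\Gamma_L\subset \mathrm O^+(L)$ be the subgroup of elements of determinant $1$ acting trivially on $L^\vee/L$. A modular form of weight $w$ is an invariant holomorphic section of the $w$th power of the tautological line bundle on $\D$, holomorphic at the cusps. The last condition is automatic for $n\ge3$.

For an arithmetic group $\Gamma$, the Baily--Borel compactification of $\Gamma\backslash\D$ is a normal projective variety \cite{BB}. Modular forms of sufficiently divisible weight are the sections of the powers of an ample line bundle on it. Its boundary has one point for each $\Gamma$-orbit of isotropic lines in $V$ and one curve for each orbit of isotropic planes, with closure relations given by inclusion. A \emph{cusp form} is a modular form of positive weight vanishing on the boundary.

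\subsection{Borcherds' criterion}

Assume that $n\ge3$, and put $\kappa=1+n/2$. For $\mu\in L^\vee/L$ and positive $m\in Q(\mu)+\Z$, set
\[
Z(m,\mu)=\sum_{x\in\mu+L,\ Q(x)=m}\D_x .
\]
Let $S_\kappa(L)$ be the space of cusp forms of weight $\kappa$ for the Weil representation of $L$. An element $g$ has components
\[
g_\mu(\tau)=\sum_{m\in Q(\mu)+\Z,\ m>0}a_g(m,\mu)e^{2\pi im\tau}.
\]
This space has a basis with rational Fourier coefficients \cite{McG}.

\begin{theorem}[{\cite[Theorem 13.3]{Bo1}, \cite[Theorem 3.1 and the correction]{Bo2}}]\label{T: Borcherds}
Let $c(m,\mu)$ be rational numbers, almost all zero, such that
\[
\sum c(m,\mu)\,a_g(m,\mu)=0\qquad\text{for all }g\in S_\kappa(L).
\]
Then a positive multiple of $\sum c(m,\mu)Z(m,\mu)$ is the divisor on $\D$ of a meromorphic modular form for $\Gamma_L$, of integral weight and trivial character.
\end{theorem}

The forms supplied by this theorem are called Borcherds products.

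\subsection{Positive relations between Fourier coefficients}

\begin{lemma}\label{L: polynomial}
Let $z_1,\dots,z_s\ne1$ be complex numbers of absolute value $1$. There is a polynomial with non-negative real coefficients and constant term $1$ which vanishes at every $z_i$.
\end{lemma}

\begin{proof}
For each $i$ choose $e_i\ge1$ with $\mathrm{Re}(z_i^{e_i})\le0$, and take the product of the polynomials $T^{2e_i}-2\,\mathrm{Re}(z_i^{e_i})\,T^{e_i}+1$.
\end{proof}

\begin{proposition}\label{P: relation}
Let $\kappa\in\frac12\Z$ with $\kappa\ge5/2$, and let $M$ and $N$ be positive integers with $4\mid N$. For infinitely many primes $\ell\equiv1\pmod N$, there are real numbers $c_0>0$ and $c_1,\dots,c_t\ge0$ such that
\[
\sum_{j=0}^t c_j\,a_h(M\ell^{2j})=0
\]
for every cusp form $h=\sum a_h(m)e^{2\pi im\tau}$ of weight $\kappa$ on $\Gamma_1(N)$.
\end{proposition}

\begin{proof}
Choose a basis of these cusp forms consisting of eigenforms for the diamond operators and for the following Hecke operators at all primes $\ell\nmid N$: the operators $T_\ell$ if $\kappa\in\Z$, and the operators $T_{\ell^2}$ otherwise. Put $w=\kappa$ in the first case and $w=2\kappa-1$ in the second. Each of the resulting systems of Hecke eigenvalues belongs to a cuspidal newform of weight $w$, whose character is defined modulo $N$. In the second case this is the Shimura correspondence \cite{Sh,Ni}, which gives cusp forms since $\kappa\ge5/2$.

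For $\ell\equiv1\pmod N$, Deligne's theorem \cite{De1} shows that each eigenvalue has the form
\[
2\ell^{(w-1)/2}\cos\theta,\qquad 0\le\theta\le\pi .
\]
For a given newform, the primes at which Deligne's bound is attained have density zero. This follows from the Sato--Tate theorem \cite[Theorem B]{BGHT}, and from Hecke's equidistribution theorem for forms with complex multiplication. So there are infinitely many primes $\ell\equiv1\pmod N$, not dividing $M$, such that $0<\theta<\pi$ for every form in our basis. Fix one of them.

Let $h$ belong to the basis, and put $b_j=\ell^{-j(\kappa-1)}a_h(M\ell^{2j})$. If $\kappa\in\Z$, the Hecke recursion gives
\[
b_j=a_h(M)\,\frac{\sin((2j+1)\theta)}{\sin\theta}.
\]
Thus $(b_j)_{j\geq 0}$ is a linear combination of the sequences $(e^{\pm2ij\theta})_j$, and $e^{\pm 2i\theta}\ne1$.

If $\kappa\notin\Z$ and $\ell^2\mid m$, the $m$th coefficient of $T_{\ell^2}h$ is
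\[
a_h(m\ell^2)+\ell^{2\kappa-2}a_h(m/\ell^2)
\]
by \cite[Theorem 1.7]{Sh}. Hence $b_{j+1}+b_{j-1}=2\cos\theta\cdot b_j$ for $j\ge1$. Thus $(b_j)_{j\geq0}$ is a linear combination of the sequences $(e^{\pm ij\theta})_j$, and $e^{\pm i\theta}\ne1$.

Apply Lemma \ref{L: polynomial} to the finitely many numbers $e^{\pm2i\theta}$, respectively $e^{\pm i\theta}$, arising from the basis. If $\sum d_jT^j$ is the resulting polynomial, then $\sum d_jb_j=0$ for every $h$ in the basis. Take $c_j=d_j\ell^{-j(\kappa-1)}$.
\end{proof}

\begin{theorem}\label{T: product}
Let $n\ge3$, and let $x_0\in L^\vee$ with $m_0=Q(x_0)>0$. For infinitely many primes $\ell$, there is a holomorphic Borcherds product of positive weight for $\Gamma_L$ which vanishes on $\D_{x_0}$, and whose zero set is a union of divisors $\D_x$ with $x\in x_0+L$ and $Q(x)=m_0\ell^{2j}$ for some $j\ge0$.
\end{theorem}

\begin{proof}
Let $\mu=x_0+L$, and let $N_0$ be a multiple of $4$ and of the level of $L$. For $g\in S_\kappa(L)$, the component $g_\mu$ is a cusp form on $\Gamma(N_0)$. So $g_\mu(N_0\tau)$ is a cusp form on $\Gamma_1(N_0^2)$. Apply Proposition \ref{P: relation} with $N=N_0^2$ and $M=N_0m_0$. Since $\ell\equiv1\pmod{N_0}$, we have $m_0\ell^{2j}\in Q(\mu)+\Z$, and we obtain
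\[
\sum_j c_j\,a_g(m_0\ell^{2j},\mu)=0\qquad\text{for all }g\in S_\kappa(L),
\]
with $c_0>0$ and $c_j\geq0$. Discard the indices with $c_j=0$. What remains is a strictly positive real solution of a system of linear equations with rational coefficients. Hence there is a strictly positive rational solution.

Theorem \ref{T: Borcherds} now gives a form whose divisor is effective and contains $\D_{x_0}$. It is therefore holomorphic. It has positive weight, since a non-zero modular form of non-positive weight is constant.
\end{proof}

\subsection{Cusp forms with admissible zeros}\label{SS: admissible}

Assume now that $V$ has Witt index two, so $n\ge2$. Let $p$ be an odd prime such that
\[
e:=v_p([L^\vee:L])\in\{0,1\},
\]
and write $L_p=L\otimes\Z_p$.

\begin{definition}
A vector $x\in L^\vee$ is \emph{admissible} if $Q(x)>0$, the space $x^\perp\subset V$ has Witt index two, and $v_p(Q(x))=-e$.
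\end{definition}

There are no admissible vectors when $n=2$.

\begin{lemma}\label{L: admissible}
\begin{enumerate}
\item If $x$ is admissible, then $L\cap x^\perp$ is self-dual at $p$.
\item If $n\ge3$, every isotropic plane $J\subset V$ is orthogonal to an admissible vector.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The vector $y=p^ex$ lies in $L_p$ and satisfies $(y,L_p)\subset p^e\Z_p=(y,y)\Z_p$. Hence $L_p=\Z_py\oplus(L_p\cap x^\perp)$. The second summand has unit discriminant.

(2) Let $J_p=(J\cap L)\otimes\Z_p$. It suffices to find $x\in L_p^\vee$ orthogonal to $J$ with $v_p(Q(x))=-e$. Indeed, we may then approximate $x$ by an element of $L^\vee\cap J^\perp$ with the same valuation. This element has positive norm because $Q$ is positive semi-definite on $J^\perp$, and its orthogonal complement contains $J$.

If $e=0$, the lattice $(L_p\cap J^\perp)/J_p$ is self-dual of rank $n-2\ge1$. As $p$ is odd, it represents a unit.

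If $e=1$, write $L_p=L_1\perp\Z_pu$ with $L_1$ self-dual and $v_p(Q(u))=1$. The radical of $L_p/pL_p$ is spanned by $u$. For $y\in L_p$ we have $Q(u+py)\equiv Q(u)\pmod{p^2}$, so $u+py$ is not isotropic. Thus $J_p/pJ_p$ meets the radical trivially, and $L_p\to\mathrm{Hom}(J_p,\Z_p)$ is surjective. We can therefore choose $y\in L_p$ such that $x=p^{-1}u+y$ is orthogonal to $J$. Then $v_p(Q(x))=-1$.
\end{proof}

\begin{proposition}\label{P: cusp}
Let $\Gamma\subset\mathrm O^+(L)$ have finite index. There is a cusp form for $\Gamma$ whose zero set in $\D$ is the union of the $\D_x$, where $x$ runs through finitely many $\Gamma$-orbits of admissible vectors.
\end{proposition}

\begin{proof}
The set of admissible vectors is stable under $\mathrm O(L)$. By taking a product of translates, it is enough to prove the statement for some subgroup of finite index in $\Gamma$.

If $n=2$, then $V\simeq(M_2(\Q),\det)$, the domain $\D$ is a product of two upper half planes, and $\Gamma$ is commensurable with the image of $\mathrm{SL}_2(\Z)^2$. The cusp form $\Delta(\tau_1)\Delta(\tau_2)$ has no zeros in $\D$.

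Let $n\ge3$, and assume that $\Gamma\subset\Gamma_L$. For an isotropic plane $J$, choose an admissible vector $x_J\perp J$ by Lemma \ref{L: admissible}. Let $f_J$ be given by Theorem \ref{T: product} for $x_0=x_J$ and a prime $\ell\ne p$. Its zeros lie on divisors $\D_x$ with $Q(x)=\ell^{2j}Q(x_J)$. By Witt's theorem $x^\perp\simeq x_J^\perp$, so each such $x$ is admissible.

The form $f_J$ vanishes on the boundary curve attached to $J$. To see this, realize $\D$ as a Siegel domain relative to $J$, with coordinates $(\tau,z,\tau')$, where $z\in(J^\perp/J)_\C$. The point $\tau$ of the boundary curve is the limit of $(\tau,z,\tau')$ as $\mathrm{Im}\,\tau'\to\infty$. Since $x_J\in J^\perp\smallsetminus J$, the divisor $\D_{x_J}$ has an equation
\[
(z,\bar x_J)+a\tau+b=0,
\]
where $\bar x_J\neq0$ is the class of $x_J$ in $J^\perp/J$. This does not involve $\tau'$ and can be solved for $z$. So every point of the boundary curve is a limit of zeros of $f_J$.

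Take the product of the $f_J$ over representatives of the finitely many $\Gamma$-orbits of isotropic planes. Every isotropic line lies in an isotropic plane, so the product vanishes on the whole boundary. Its zero set in $\Gamma\backslash\D$ is algebraic and has finitely many irreducible components. Thus finitely many orbits of vectors suffice.
\end{proof}

\section{Cohomological dimension of integral models}\label{S: models}

We keep the assumptions of subsection \ref{SS: admissible}: the Witt index is two, $p$ is odd, and $p^2\nmid[L^\vee:L]$.

\subsection{Integral models and their compactifications}\label{SS: facts}

Let $G=\GSpin(V)$ and $K_p=G(\Q_p)\cap C(L_p)^\times$, where $C(L_p)$ is the Clifford algebra. Let $K^p\subset G(\A_f^p)$ be a sufficiently small compact open subgroup. After changing $L$ away from $p$, we may assume that $K=K_pK^p$ stabilizes $L\otimes\widehat\Z$.

The Shimura variety $\Sh_K$ is of Hodge type and is defined over $\Q$. The spinor norm maps $K_p$ onto $\Z_p^\times$, so $G(\A_f^p)$ acts transitively on the set of geometric components. Each complex component therefore has the form $\Gamma_g\backslash\D$ with $g\in G(\A_f^p)$. Here $\Gamma_g$ has finite index in $\mathrm O^+(gL)$, and $gL=V\cap g(L\otimes\widehat\Z)$ is an even lattice which agrees with $L$ at $p$.

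Let $\ES=\ES_K$ be the integral model of $\Sh_K$ over $\Z_{(p)}$ constructed by Kisin \cite{Ki} for $e=0$ and by Madapusi Pera \cite{MP1} for $e=1$. These models are compatible with the action of $G(\A_f^p)$. We use the following properties.

\begin{theorem}\label{T: facts}
\begin{enumerate}
\item {\rm(\cite{Ki,MP1})} The scheme $\ES$ is normal and flat over $\Z_{(p)}$. It is \'etale locally isomorphic to the quadric $Q=0$ in $\mathbb P(L_{(p)})$. In particular, its geometric fibers are normal local complete intersections of dimension $n$.
\item {\rm(\cite{MP1}, \cite[\S4.4]{AGHM})} For any isometric embedding of $L_{(p)}$ as a direct summand of a self-dual $\Z_{(p)}$-lattice $\widetilde L$ of signature $(\tilde n,2)$, the scheme $\ES$ is the normalization in $\Sh_K$ of the smooth model attached to $\widetilde L$, at a compatible level.
\item {\rm(\cite[\S5.2]{MP2})} The scheme $\ES$ is open in a normal, flat, projective $\Z_{(p)}$-scheme $\ES^*$ whose generic fiber is the Baily--Borel compactification. The boundary $\partial=\ES^*\smallsetminus\ES$ is a finite union of locally closed subschemes which are flat over $\Z_{(p)}$. There is an ample line bundle $\omega$ on $\ES^*$ whose restriction to each complex component is the bundle of modular forms of some fixed positive weight.
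\item {\rm(\cite[Corollary 4.1.11]{MP2})} Specialization is a bijection between the connected components of the geometric generic fiber of $\ES$ and those of its geometric special fiber.
\end{enumerate}
\end{theorem}

\subsubsection{}\label{vertical}
By (3), the generic fiber of $\partial$ is dense in $\partial$, and both fibers of $\partial$ have dimension one. Let $R=H^0(\ES^*,\OO)$. By (1) and (4), the ring $R$ is finite \'etale over $\Z_{(p)}$, and the fibers of $\ES\to\operatorname{Spec}R$ are geometrically integral. Since $n\ge2$, no component of the special fiber of $\ES^*$ lies in $\partial$. Hence the vertical prime divisors of $\ES^*$ correspond bijectively to the maximal ideals of $R$, and their valuations restrict to the normalized valuations of $R$.

\subsubsection{}\label{special}
Let $g\in G(\A_f^p)$, and let $x\in(gL)^\vee$ be admissible. By Lemma \ref{L: admissible}, the lattice $L'=gL\cap x^\perp$ has signature $(n-1,2)$ and Witt index two, and it is self-dual at $p$. Let $G'=\GSpin(x^\perp)\subset G$ and $K'=G'(\A_f)\cap gKg^{-1}$, shrunk away from $p$ if necessary. Then $K'_p=G'(\Q_p)\cap C(L'_p)^\times$, so there is an integral model $\ES_{g,x}$ of the same kind as $\ES$, of relative dimension $n-1$.

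Apply Theorem \ref{T: facts} (2) to $L'_{(p)}\subset L_{(p)}\subset\widetilde L$, and compose with the action of $g$. We get a finite morphism
\[
\ES_{g,x}\longrightarrow\ES .
\]
On complex points, its image contains the image of $\D_x$ in $\Gamma_g\backslash\D$.

\subsection{Extension of the cusp forms}

\begin{proposition}\label{P: step}
There is a closed subscheme $Y\subset\ES$ such that $\ES\smallsetminus Y$ is affine and $Y$ is contained, as a set, in the union of the images of finitely many of the schemes $\ES_{g,x}$. For $n=2$, the scheme $\ES$ is affine.
\end{proposition}

\begin{proof}
Apply Proposition \ref{P: cusp} to each complex component, and raise the resulting forms to suitable powers. We obtain an integer $a>0$, finitely many pairs $(g,x)$ as in \ref{special}, and a section of $\omega^a$ on $\ES^*_\C$ with the following property. If $W\subset\ES$ is the union of the images of the $\ES_{g,x}$, then
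\begin{equation}\label{E: zeros}
\text{the section vanishes on }\partial_\C\text{ and has no zero outside }\partial_\C\cup W_\C .
\end{equation}
The set $W$ is closed in $\ES$, and it is empty if $n=2$.

By Chevalley's theorem, condition \eqref{E: zeros} defines a constructible subset of the affine space over $\Q$ attached to $H^0(\ES^*_\Q,\omega^a)$. This subset has a complex point, so it has a point over a number field. Take the product of the Galois conjugates of such a point. After changing $a$, we get a section $f\in H^0(\ES_\Q^*,\omega^a)$ satisfying \eqref{E: zeros}.

By \ref{vertical} and weak approximation, we may multiply $f$ by a unit of $R[1/p]$ so that it has order zero along every vertical prime divisor. As $\ES^*$ is normal, $f$ then extends to a section of $\omega^a$ on $\ES^*$. Its zero locus $Z$ has pure codimension one and no vertical component. So $Z$ is the closure of its generic fiber, and
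\[
\partial\subset Z\subset\partial\cup W .
\]
Put $Y=Z\cap\ES$. Then $Y\subset W$, and $\ES\smallsetminus Y=\ES^*\smallsetminus Z$ is affine because $\omega$ is ample.
\end{proof}

\subsection{The main results}

\begin{theorem}\label{T: main}
For every field $k$ of characteristic $0$ or $p$,
\[
\vas(\ES)=\cd(\ES)=\vas(\ES_k)=\cd(\ES_k)=n-2 .
\]
If $k$ is algebraically closed, then also $\pcd(\ES_k)=n-2$.
\end{theorem}

\begin{proof}
We prove that $\vas(\ES)\le n-2$ by induction on $n$, for all lattices and levels as in \ref{SS: facts}. For $n=2$ this is Proposition \ref{P: step}. Let $n\ge3$, take $Y$ as in that proposition, and let $\ES'$ be the disjoint union of the corresponding schemes $\ES_{g,x}$. The morphism $Y\times_{\ES}\ES'\to Y$ is finite and surjective, and its source is closed in $\ES'$. By Lemma \ref{L: vas} and the induction hypothesis,
\[
\vas(Y)\le\vas(\ES')\le n-3 .
\]
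Since $\ES\smallsetminus Y$ is affine, $\vas(\ES)\le n-2$.

For the lower bound, recall that $\ES_k^*$ is projective of dimension $n$ and that $\partial_k$ has dimension one. By prime avoidance, there are two sections of positive powers of $\omega$ with no common zero on $\partial_k$. Their common zero locus $T$ is a projective closed subscheme of $\ES_k$ of dimension at least $n-2$. Hence $\cd(\ES_k)\ge n-2$. The morphism $\ES_k\to\ES$ is affine, so Lemma \ref{L: vas} and Proposition \ref{P: coherent} give
\[
n-2\le\cd(\ES_k)\le\cd(\ES)\le\vas(\ES)\le n-2
\]
and $\cd(\ES_k)\le\vas(\ES_k)\le\vas(\ES)$.

Finally, let $k$ be algebraically closed. Proposition \ref{P: perverse} gives $\pcd(\ES_k)\le n-2$. The intersection complex of an irreducible component of $T$ has non-zero cohomology in the degree equal to the dimension of that component. This gives the reverse inequality.
\end{proof}

We now drop the assumptions on the Witt index and on $p$.

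\begin{corollary}\label{C: complex}
Let $V$ be a rational quadratic space of signature $(n,2)$, $n\geq1$, and Witt index $r$. Let $\Gamma$ be an arithmetic subgroup of $\mathrm O(V)$ preserving $\D$. Then $\cd(\Gamma\backslash\D)=n-r$.
\end{corollary}

\begin{proof}
Write $X=\Gamma\backslash\D$. If $r=0$, then $X$ is projective. Otherwise the Baily--Borel boundary has dimension $r-1$, so $X$ contains a projective subvariety of dimension $n-r$. This gives the lower bound. For $r=1$, the upper bound is Lichtenbaum's theorem.

For $r=2$, choose an even lattice $L\subset V$ and an odd prime $p\nmid[L^\vee:L]$. The variety $X$ and a component of $\ES_\C$ have a common finite cover, since the two arithmetic groups are commensurable. Thus $\cd(X)\le\vas(X)\le n-2$ by Lemma \ref{L: vas}, Proposition \ref{P: coherent} and Theorem \ref{T: main}.
\end{proof}

\begin{remark}\label{R: honest}
At each step of the induction we choose new cusp forms on the schemes $\ES_{g,x}$. We have no control over whether their zero sets agree where two branches of $Y$ meet. Nor can we put all such intersections into the next stratum, since in low dimensions they may have Witt index less than two. This is why the argument gives only a virtual affine stratification for $n\ge4$.
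\end{remark}

\section{Applications and examples}\label{S: applications}

\subsection{The boundary of the minimal compactification}

Keep the notation of Theorem \ref{T: main}. Write $X=\ES_k$ and $X^*=\ES_k^*$, and let $\I\subset\OO_{X^*}$ be the ideal of the boundary.

\begin{corollary}\label{C: formal}
Let $\E$ be a coherent sheaf on $X^*$ which is locally free on $X$. Then
\[
H^0(X^*,\E)\longrightarrow\varprojlim_N H^0(X^*,\E/\I^N\E)
\]
is bijective.
\end{corollary}

\begin{proof}
Let $\mathcal K^\bullet$ be the dualizing complex of $X^*$. By Theorem \ref{T: facts} (1), its restriction to $X$ is $\mathcal K_X[n]$ for a line bundle $\mathcal K_X$. Grothendieck duality and Deligne's formula \cite{De2} give
\[
\varinjlim_N H^i(X^*,\I^N\E)^\vee\simeq\varinjlim_N\mathrm{Ext}^{-i}(\I^N\E,\mathcal K^\bullet)\simeq H^{n-i}(X,\E^\vee\otimes\mathcal K_X).
\]
By Theorem \ref{T: main}, the last group vanishes for $i=0,1$. Hence $\varprojlim_NH^i(X^*,\I^N\E)=0$ for $i=0,1$. Now take the inverse limit of the cohomology sequences of
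\[
0\to\I^N\E\to\E\to\E/\I^N\E\to0.
\]
It is exact because all terms are finite dimensional.
\end{proof}

For $\E$ a power of $\omega$, this says that every formal modular form along the boundary is a modular form over $k$.

\begin{corollary}\label{C: connected}
Let $h:Z\to X^*$ be a finite morphism, where $Z$ is an irreducible variety of dimension $n$. Then $h^{-1}(\partial_k)$ is connected.
\end{corollary}

\begin{proof}
Suppose that it is the disjoint union of non-empty closed subsets $Z_1$ and $Z_2$, and put $U_i=Z\smallsetminus Z_i$. Then $\cd(U_i)\le n-1$ by Lichtenbaum's theorem. Also $\cd(U_1\cap U_2)\le n-2$, since $U_1\cap U_2$ is finite over $X$. The Mayer--Vietoris sequence gives $\cd(Z)\le n-1$. This is impossible, as $Z$ is projective of dimension $n$.
\end{proof}

\subsection{K3 surfaces}

Let $U$ be the hyperbolic plane and $E_8$ the positive definite root lattice, and take
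\[
L_d=U^{\oplus2}\oplus E_8^{\oplus2}\oplus\langle2d\rangle .
\]
This lattice has signature $(19,2)$ and discriminant $2d$. By the Torelli theorem and the surjectivity of the period map, $\mathscr F_{2d}$ is an arithmetic quotient of its domain $\D$. Corollary \ref{C: complex} gives $\cd(\mathscr F_{2d})=17$. By Theorem \ref{T: main}, the reduction of the corresponding Shimura variety also has cohomological dimension $17$ at every odd prime $p$ with $p^2\nmid d$.

In the same way, the period space of cubic fourfolds, where $n=20$, has cohomological dimension $18$.

\subsection{Siegel threefolds}

Let $n=3$ and $r=2$, so that $G\simeq\mathrm{GSp}_4$. The cases $e=0$ and $e=1$ give the hyperspecial and paramodular levels at $p$. The subscheme $Y$ of Proposition \ref{P: step} has an affine finite cover, so it is affine by Chevalley's theorem. Thus $\ES$ is the disjoint union of an affine open subscheme and an affine closed subscheme, and here the stratification is an actual one.

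Some restriction on the level at $p$ is necessary in Theorem \ref{T: main}. At Iwahori level, the supersingular locus of the Siegel threefold contains surfaces isomorphic to $\mathbb P^1\times\mathbb P^1$; see \cite[\S6.3]{SYZ}. The special fiber then has cohomological dimension at least $2$, while the generic fiber has cohomological dimension $1$.

\end{document}
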